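\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\sE}{{\mathcal E}}
\newcommand{\sF}{{\mathcal F}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sS}{{\mathcal S}}
\newcommand{\db}{\overline{\partial}}
\newcommand{\Hom}{\operatorname{Hom}}

\title[Higher syzygies of abelian varieties]{Buser-Sarnak invariant and an additive bound for higher syzygies of abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent {\bf Abstract.} {\it We prove that an $n$-dimensional polarized abelian variety $(A,L)$ has property $(N_p)$ as soon as its Buser-Sarnak invariant is at least $C_0(n+p)$, where $C_0$ is an absolute constant. Up to the value of $C_0$, this is optimal for every $n$ and $p$. The bound known before was of order $n(p+2)$. It follows that, for another absolute constant $C_1$, a general $(A,L)$ of any polarization type with $h^0(A,L)\geq (C_1(1+p/n))^n$ has property $(N_p)$.}

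\section{Introduction and Statement of Results}\label{S1}

Throughout, $(A,L)$ is a polarized complex abelian variety of dimension $n$. Its section ring $\bigoplus_{q\geq0}H^0(A,L^{\otimes q})$ is a graded module over the polynomial ring $\operatorname{Sym}H^0(A,L)$, and we study the first steps of its minimal free resolution. For an integer $p\geq 0$, one says that $L$ has {\it property $(N_p)$} if the section ring is generated as an algebra in degree one and, for $1\leq i\leq p$, the $i$-th term of the resolution is generated in degree $i+1$. Thus $(N_0)$ is projective normality, $(N_1)$ asks in addition that the ideal of $A$ be generated by quadrics, $(N_2)$ that the relations among these quadrics be generated by linear ones, and so on.

Write $A=\C^n/\Lambda$, and let $H$ be the positive definite Hermitian form on $\C^n$ representing $c_1(L)$. The {\it Buser-Sarnak invariant} is
\begin{equation}\label{1.1}
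m(A,L):=\min_{\lambda\in\Lambda\setminus\{0\}}H(\lambda,\lambda).
\end{equation}
By Buser and Sarnak \cite{BS} in the principal case and Bauer \cite[Theorem 1]{Ba} in general, each polarization type contains a member with
\begin{equation}\label{1.2}
m(A,L)\geq\frac1\pi\big(2\,n!\,h^0(A,L)\big)^{1/n}>\frac{n}{\pi e}\,h^0(A,L)^{1/n}.
\end{equation}
Hwang and To \cite{HT} discovered that long periods force projective normality. From \eqref{1.2} they concluded that $(N_0)$ holds for a general $(A,L)$ with $h^0(A,L)\geq (8n)^n/(2\,n!)$. Lazarsfeld, Pareschi and Popa \cite{LPP} then proved $(N_p)$ whenever the Seshadri number of $L$ exceeds $n(p+2)$. That number is at least $\frac\pi4m(A,L)$ by \cite{La}, so one has the following.

\begin{thm}[{\cite{HT} for $p=0$; \cite[Theorem A]{LPP}}]\label{T1.1}
If $m(A,L)>\frac4\pi\, n(p+2)$, then $L$ has property $(N_p)$.
\end{thm}

For powers of line bundles and for general abelian varieties more is known.

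\begin{thm}[\cite{Pa}, \cite{I2}, \cite{I3} respectively]\label{T1.2}
{\rm (i)} For $k\geq p+3$, the bundle $L^{\otimes k}$ has property $(N_p)$.

{\rm (ii)} A general $(A,L)$ of type $(1,\dots,1,d)$ with $d\geq\sum_{i=0}^n(p+2)^i$ has property $(N_p)$.

{\rm (iii)} A general $(A,L)$ of any type with $h^0(A,L)>2^{2n-1}$ has property $(N_0)$.
\end{thm}

See \cite{I1} and \cite{Ji} for criteria in terms of the degrees of abelian subvarieties. All of these results are instances of one theorem of Jiang-Pareschi \cite{JP} and Caucci \cite{Ca}: property $(N_p)$ holds if the basepoint-freeness threshold of $L$ is less than $1/(p+2)$. This threshold is at least $h^0(A,L)^{-1/n}$ (see \cite{I1}). Hence that theorem can only apply when
\begin{equation}\label{1.3}
h^0(A,L)>(p+2)^n.
\end{equation}

Our main result replaces the product of $n$ and $p$ in Theorem \ref{T1.1} by their sum.

\begin{thm}\label{T1.3}
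There is an absolute constant $C_0$ with the following property. For all $n\geq1$ and $p\geq0$, every $n$-dimensional polarized abelian variety $(A,L)$ with
\[
m(A,L)\geq C_0\,(n+p)
\]
has property $(N_p)$.
\end{thm}

For every pair $(n,p)$ the statement becomes false if $C_0$ is replaced by $1/10$ (Remark \ref{R5.3}). So Theorem \ref{T1.3} determines, up to a universal factor, how long the periods must be to guarantee $(N_p)$. It has the following consequence.

\begin{thm}\label{T1.4}
Put $C_1=\pi eC_0$. A general $n$-dimensional polarized abelian variety $(A,L)$ of any given type has property $(N_p)$ if
\[
h^0(A,L)\geq C_1^{\,n}\Big(1+\frac pn\Big)^n.
\]
In particular, given $k\geq1$ and any type, the power $L^{\otimes k}$ on a general $(A,L)$ has property $(N_p)$ for $0\leq p\leq(k/C_1-1)\,n$.
\end{thm}

For $p=n$, Theorem \ref{T1.4} asks for $(2C_1)^n$ sections, whereas \eqref{1.3} asks for more than $n^n$. Exponentially many sections are needed already for $(N_0)$, since a dimension count gives $h^0(A,L)\geq2^{n+1}-1$ in that case. Likewise, on a general principally polarized abelian variety, a fixed large power of the polarization has $(N_p)$ for $p$ proportional to $n$, in contrast with the range $p\leq k-3$ of Theorem \ref{T1.2}(i).

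The constant $C_0$ is effective but large, so nothing is gained over the earlier results when $n$ or $p$ is small. Our proof uses the flat metric in an essential way, and it does not give the corresponding statement for the Seshadri number.

Here is an outline of the proof. One has to show that $M^{\otimes j}\otimes L^{\otimes q}$ has no higher cohomology for $j\leq p+1$ and $q\geq1$, where $M$ is the kernel of $H^0(A,L)\otimes\sO_A\to L$. The approach through multiplier ideals spends positivity of order $n$ on each factor $M$. We use instead an integral operator, supported near the diagonal of $A\times A$, that preserves Dolbeault classes (Proposition \ref{P2.2}), and we show that it is a contraction. Its kernel is built from {\it weights} in the sense of Berndtsson and Andersson \cite{BA}, \cite{An}. Weights for vector bundles, and their use for vanishing theorems on projective spaces and Grassmannians, are due to G\"otmark, Samuelsson and Sepp\"anen \cite{Go}, \cite{GSS}. The new ingredients are an explicit weight for $M$ (Proposition \ref{P4.2}), obtained by truncating and periodizing a division formula for entire functions, and a weighted supremum norm adapted to it. In this norm each factor $M$ costs only an absolute constant, and the dimension is paid for once (Lemma \ref{L5.1}). The total cost $C^{n+j}$ is then absorbed by the Gaussian decay coming from $L$.

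\section{Weights near the diagonal of $A\times A$}\label{S2}

This section fixes notation and gives the form of Koppelman's formula that we need. The letter $C$ denotes absolute constants, which may change from line to line. Constants with a subscript are absolute and fixed.

Write $x\cdot y=\sum_a x_ay_a$, and choose linear coordinates on $\C^n$ with $\pi H(x,y)=x\cdot\bar y$. Let $|x|$ be the Euclidean norm and $d(\cdot,\cdot)$ the induced distance on $A$, and put
\[
\mu:=\min_{\lambda\in\Lambda\setminus\{0\}}|\lambda|^2=\pi\, m(A,L).
\]
Let $R>0$ satisfy $8n\leq R^2\leq\mu/4$. On the tubular neighborhood
\[
W:=\{(z,w)\in A\times A\mid d(z,w)<R\}
\]
of the diagonal, the shortest representative $\delta\in\C^n$ of $z-w$ is a holomorphic function. When we lift $(z,w)$ to $\C^n\times\C^n$, we do so with $z-w=\delta$.

We work with forms generated by $dw_a$, $d\bar w_a$ and $d\bar z_a$. If the coefficients of a form $\eta$ lie in a normed space, $\|\eta\|$ denotes the {\it sum} of the norms of its coefficients in the monomial basis. This norm is submultiplicative under wedge products. With $\Omega:=\sum_a dw_a\wedge d\bar w_a$, one has
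\begin{equation}\label{2.1}
\|v\cdot d\bar w\|\leq\sqrt n\,|v|,\qquad \|e^{\tau\Omega}\|=(1+\tau)^n\qquad(v\in\C^n,\ \tau\geq0).
\end{equation}
Let $\iota$ be contraction with $\sum_a\delta_a\,\partial/\partial w_a$, and put $\nabla:=\iota-\db$, where $\db$ acts in both $z$ and $w$. Then $\nabla$ is an odd derivation and $\nabla^2=0$.

\begin{definition}\label{D2.1}
A {\it weight} for a holomorphic vector bundle $\sE$ on $A$ is a smooth $\Hom(\sE_w,\sE_z)$-valued form $g=g_0+\dots+g_n$ on $W$ such that $g_k$ has bidegree $(k,k)$ and involves only $dw$ and $d\bar w$, $\nabla g=0$, and $g_0$ is the identity on the diagonal.
\end{definition}

Weights have even degree, so the product of weights for two bundles is a weight for their tensor product.

By the Appell-Humbert theorem, $L$ is given by a factor of automorphy $\kappa(\lambda)e^{x\cdot\bar\lambda+|\lambda|^2/2}$ with $|\kappa(\lambda)|=1$. It carries the metric $|f|(x):=|f(x)|e^{-|x|^2/2}$. Multiplication by $e^{\delta\cdot\bar w}$ is a well-defined map $L_w\to L_z$ of norm $e^{-|\delta|^2/2}$. Since $\iota\Omega=\delta\cdot d\bar w=\db(\delta\cdot\bar w)$, the form
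\begin{equation}\label{2.2}
g^L:=e^{\delta\cdot\bar w}\,e^{\Omega}
\end{equation}
is a weight for $L$.

The next statement is a variant of the formulas in \cite{An} and \cite{GSS}. We include the proof because we need the bound on $\Phi$.

\begin{proposition}\label{P2.2}
For each $\nu\geq1$ there is a smooth scalar form $\Phi$ on $W$, with $\|\Phi\|\leq Cn$ and with compact support in $\{R/2\leq|\delta|<R\}$, such that the following holds. If $g$ is a weight for $\sE$ and $\alpha$ is a smooth $\db$-closed $\sE$-valued $(0,\nu)$-form on $A$, then the fiber integral
\begin{equation}\label{2.3}
(\sS\alpha)(z):=\int_w\Phi\wedge g\wedge\alpha(w)
\end{equation}
is $\db$-closed and has the same Dolbeault class as $\alpha$.
\end{proposition}

\begin{proof}
Off the diagonal, put $s=|\delta|^{-2}\,\bar\delta\cdot dw$ and $u=u_1+\dots+u_n$, where
\[
u_k:=s\wedge(\db s)^{k-1}=|\delta|^{-2k}(\bar\delta\cdot dw)\wedge\Big(\sum_a d\bar\delta_a\wedge dw_a\Big)^{k-1}.
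\]
We have $\iota s=1$ and $\iota\db s=0$. As $\iota$ is injective on forms of degree $n$ in $dw$, it follows that $(\db s)^n=0$. Hence $\nabla u=1$ and $\nabla(u\wedge g)=g$. The part of degree $n$ in $dw$ of the last identity reads $\db\Psi=-g_n$, where $\Psi:=\sum_k u_k\wedge g_{n-k}$. Since $g_n$ contains every $d\bar w_a$ and $\nu\geq1$, the form $\Psi\wedge\alpha(w)$ is $\db$-closed.

Let $\chi=\chi_0(|\delta|/R)$, where $\chi_0$ is a fixed smooth function equal to $1$ on $[0,\frac12]$ and to $0$ on $[\frac34,\infty)$. Let $\psi$ be a smooth $\db$-closed $\sE^*$-valued $(n,n-\nu)$-form on $A$. Then $\Xi:=\psi(z)\wedge\Psi\wedge\alpha(w)$ is a $d$-closed $(2n,2n-1)$-form off the diagonal, and Stokes' theorem gives
\[
\int_W\db\chi\wedge\Xi=-\lim_{\epsilon\to0}\int_{|\delta|=\epsilon}\Xi=\pm(2\pi\sqrt{-1})^n\int_A\psi\wedge\alpha,
\]
with a sign depending only on $n$ and $\nu$. To see the second equality, use $(z,\delta)$ as coordinates. The terms with $k<n$ are $O(\epsilon^{3-2n})$ and do not contribute to the limit. Modulo $dz$, the form $u_n$ is $\pm(2\pi\sqrt{-1})^n$ times the Bochner-Martinelli form in $\delta$, and $g_0$ tends to the identity.

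Take $\Phi=\pm(2\pi\sqrt{-1})^{-n}\,\db\chi\wedge u$ with the appropriate sign. Then $\int_A\psi\wedge(\alpha-\sS\alpha)=0$ for every $\psi$ as above, so $\alpha-\sS\alpha$ is $\db$-exact by Serre duality. Finally, $\|\db\chi\|\leq C\sqrt n/R\leq C$. On the support of $\db\chi$ we have $|\delta|^2\geq2n$, so that $\|u_k\|\leq\sqrt n\,|\delta|^{1-2k}(2n)^{k-1}\leq1$ there.
\end{proof}

\section{A division formula for entire functions}\label{S3}

We now construct the local model of the weight for $M$. The lattice plays no role in this section. We keep the assumption $R^2\geq8n$, and $\delta\in\C^n$ is a parameter with $|\delta|\leq R$.

Consider forms $X$ in $dw$ and $d\bar w$ whose coefficients are linear operators, depending polynomially on $\delta$, on the space of entire functions $\varphi(\xi)$, $\xi\in\C^n$. For such $X$ we define
\begin{equation}\label{3.1}
\nabla X:=\iota X-\sum_a d\bar w_a\wedge(\xi_aX-X\xi_a),
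\end{equation}
where $\xi_a$ stands for the multiplication operator. The notation will be justified by \eqref{4.2}. Write $\partial\varphi=(\partial_1\varphi,\dots,\partial_n\varphi)$ and $D\varphi=\sum_a\partial_a\varphi\,dw_a$, and set
\begin{align}
(B\varphi)(\xi)&:=\int_0^1e^{(1-t)\Omega}\wedge(D\varphi)(t\xi)\,dt,\label{3.2}\\
(G\varphi)(\xi)&:=\int_0^1e^{(1-t)\Omega}\wedge\Big[(\xi-\delta)\cdot(\partial\varphi)(t\xi)\label{3.3}\\
&\qquad\qquad\qquad+(1-t)\big((\xi-\delta)\cdot d\bar w\big)\wedge(D\varphi)(t\xi)\Big]dt.\nonumber
\end{align}
Note that $(G\varphi)(\delta)=0$. We abbreviate $\theta:=\xi\cdot d\bar w$ and $r:=|\xi|$, and we let $I$ be the identity operator.

\begin{lemma}\label{L3.1}
If $\varphi(0)=0$, then $(I-\nabla B)\varphi=G\varphi$.
\end{lemma}

\begin{proof}
We have $\sum_a d\bar w_a\wedge D(\xi_a\varphi)=-\varphi\,\Omega+\theta\wedge D\varphi$. Hence \eqref{3.1} gives
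\begin{align*}
((\nabla B)\varphi)(\xi)=\int_0^1e^{(1-t)\Omega}\wedge\Big[&\delta\cdot(\partial\varphi)(t\xi)-\varphi(t\xi)\,\Omega\\
&+(1-t)\big((\delta-\xi)\cdot d\bar w\big)\wedge(D\varphi)(t\xi)\Big]dt.
\end{align*}
Adding \eqref{3.3}, we obtain $\int_0^1\frac{d}{dt}\big(e^{(1-t)\Omega}\varphi(t\xi)\big)\,dt=\varphi(\xi)$.
\end{proof}

Let $\sF$ be the normed space of entire functions $\varphi$ with $\varphi(0)=0$ and
\[
\|\varphi\|:=\sup_\xi\frac{|\varphi(\xi)|\,e^{-|\xi|^2/2}}{1+|\xi|}<\infty.
\]
For $X$ as above, $X(\xi)$ denotes the $\sF^*$-valued form $\varphi\mapsto(X\varphi)(\xi)$. Let $\|\varphi\|\leq1$, let $v$ be a unit vector, and let $t=1-\tau\in[0,1]$. On the circle $\eta=t\xi+\zeta v$, $|\zeta|=(1+|v\cdot\bar\xi|)^{-1}$, we have $|\eta|\leq r+1$ and $|\eta|^2\leq t^2r^2+3$. Since $1-t^2\geq\tau$, Cauchy's estimate yields
\begin{equation}\label{3.4}
e^{-r^2/2}\,|v\cdot(\partial\varphi)(t\xi)|\leq C\,(1+|v\cdot\bar\xi|)(1+r)\,e^{-\tau r^2/2}.
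\end{equation}
Summing over the coordinate directions, we see that the $\sF^*$-valued form $\varphi\mapsto e^{-r^2/2}(D\varphi)(t\xi)$ has norm at most
\begin{equation}\label{3.5}
C\,(n+\sqrt n\,r)(1+r)\,e^{-\tau r^2/2}.
\end{equation}

In order to sum over the lattice later, we truncate $B$ in the degree. For an integer $K\geq1$ and $k\geq0$, put
\[
c_k':=-\frac1K\max\Big\{1-\frac{|k-2K|}{K},\,0\Big\},\qquad c_k:=1+\sum_{l<k}c_l'.
\]
Then $0\leq c_k\leq1$, with $c_k=1$ for $k\leq K$ and $c_k=0$ for $k\geq3K$. If $\psi=\sum_k\psi_k$ is the expansion of an entire function into homogeneous polynomials, let $P\psi=\sum c_k\psi_k$ and $P'\psi=\sum c_k'\psi_k$. Define
\[
B':=PB,\qquad B'':=B-B'.
\]
Since $P\xi_a-\xi_aP=\xi_aP'$, we get from \eqref{3.1} that
\begin{equation}\label{3.6}
\nabla B'=P\,\nabla B+\theta\wedge P'B,\qquad\nabla B''=(I-P)\nabla B-\theta\wedge P'B.
\end{equation}
In particular, $B'$ and $\nabla B'$ take values in polynomials in $\xi$ of degree at most $3K$.

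We will also use the inequalities
\begin{equation}\label{3.7}
\|(PX)(\xi)\|\leq6\sup_{|\zeta|=1}\|X(\zeta\xi)\|,\qquad\|(P'X)(\xi)\|\leq\frac1K\sup_{|\zeta|=1}\|X(\zeta\xi)\|.
\end{equation}
They hold because Fej\'er kernels are nonnegative and have mean one. Indeed, $-KP'$ is the average over the rotations $\xi\mapsto\zeta\xi$ against $\zeta^{-2K}$ times a Fej\'er kernel. Moreover, summation by parts gives
\[
c_k=\sum_{l=K}^{3K-1}(l+1)(c'_{l+1}-c'_l)\max\Big\{1-\frac k{l+1},\,0\Big\},
\]
where $|c'_{l+1}-c'_l|=K^{-2}$. So $P$ is a combination of Fej\'er means whose coefficients have absolute sum at most $6$.

\begin{proposition}\label{P3.2}
There is an absolute constant $C_2\geq4$ such that the following hold whenever $K\geq C_2R^2$.
\begin{itemize}
\item[(a)] If $r\leq2R$, then $\|B''(\xi)\|\leq e^{-K/2}$ and $\|(\nabla B'')(\xi)\|\leq e^{-K/2}$.
\item[(b)] If $r\geq8\sqrt K$, then $\|B'(\xi)\|\leq e^{r^2/4}$ and $\|(\nabla B')(\xi)\|\leq e^{r^2/4}$.
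\item[(c)] If $r\geq2R$, then $\|(I-\nabla B')(\xi)\|\leq C\,r\,e^{r^2/2}$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $X$ be $B$ or $\nabla B$. By Lemma \ref{L3.1}, $\nabla B=I-G$ on $\sF$. So \eqref{2.1}, \eqref{3.4}, \eqref{3.5} and $R^2\geq8n$ give the crude bound $\|X(\xi)\|\leq e^{CR^2+r^2}$ for all $\xi$. By Cauchy's estimate, the part $X_k(\xi)$ of degree $k$ in $\xi$ satisfies
\begin{equation}\label{3.8}
\|X_k(\xi)\|\leq(r/\rho)^k\,e^{CR^2+\rho^2}\qquad\text{for every }\rho>0.
\end{equation}

(a) By \eqref{3.6}, only the $X_k$ with $k>K$ enter into $B''$ and $\nabla B''$. Take $\rho=4R$ in \eqref{3.8}, and use $\|\theta\|\leq2\sqrt nR$. Both norms are then at most $e^{CR^2}2^{-K}$, which is at most $e^{-K/2}$ if $C_2$ is large.

(b) Now only the $X_k$ with $k<3K$ enter. Take $\rho=\sqrt K$ and put $y=r^2/K\geq64$. We have $\|\theta\|\leq K\sqrt y$, and the factor $e^{CR^2}$ in \eqref{3.8} is at most $e^K$ if $C_2$ is large. So both norms are at most
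\[
3K(1+K\sqrt y)\,e^{2K}y^{(3K-1)/2}\leq e^{4K}y^{2K}\leq e^{Ky/4}=e^{r^2/4}.
\]

(c) By Lemma \ref{L3.1} and \eqref{3.6}, on $\sF$ we have
\begin{equation}\label{3.9}
I-\nabla B'=(I-P)+PG-\theta\wedge P'B.
\end{equation}
Since $r\geq2R$, we have $\|e^{\tau\Omega}\|\leq e^{\tau n}\leq e^{\tau r^2/4}$ and $|\xi-\delta|\leq2r$, and \eqref{3.5} is at most $C\sqrt n\,r^2e^{-\tau r^2/2}$. Therefore
\begin{align*}
e^{-r^2/2}\|B(\xi)\|&\leq C\int_0^1\sqrt n\,r^2e^{-\tau r^2/4}\,d\tau\leq C\sqrt n,\\
e^{-r^2/2}\|G(\xi)\|&\leq C\int_0^1(r^3+\tau nr^3)\,e^{-\tau r^2/4}\,d\tau\leq C\Big(r+\frac nr\Big)\leq Cr,
\end{align*}
and also $e^{-r^2/2}\|I(\xi)\|\leq1+r$. These bounds depend only on $r$, so we may apply \eqref{3.7} to each term of \eqref{3.9}. The first two terms contribute at most $Cre^{r^2/2}$. The third contributes at most $C(n/K)\,re^{r^2/2}$, and $n\leq K$.
\end{proof}

\section{A weight for the kernel bundle}\label{S4}

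In this section the operator $G$ is transplanted to $A$. We assume that $R$ and the integer $K$ satisfy
\begin{equation}\label{4.1}
R^2\geq8n,\qquad K\geq C_2R^2,\qquad\mu\geq256K.
\end{equation}

For $w\in\C^n$, define an operator $U_w$ on entire functions by
\[
(U_wf)(\xi)=f(w+\xi)\,e^{-\xi\cdot\bar w-|w|^2/2},\qquad(U_w^{-1}\psi)(x)=\psi(x-w)\,e^{x\cdot\bar w-|w|^2/2}.
\]
Then $|U_wf|(\xi)=|f|(w+\xi)$. The operators $T_\lambda:=\kappa(\lambda)^{-1}U_\lambda$ form an action of $\Lambda$ whose space of invariants is $V:=H^0(A,L)$. Also, $U_{w+\lambda}$ is a scalar multiple of $U_wT_\lambda$. Differentiation gives
\[
\frac{\partial U_w}{\partial\bar w_a}=-\Big(\xi_a+\frac{w_a}2\Big)U_w,\qquad\frac{\partial U_w^{-1}}{\partial\bar w_a}=U_w^{-1}\Big(\xi_a+\frac{w_a}2\Big).
\]
Hence the two operators called $\nabla$ are related by
\begin{equation}\label{4.2}
\nabla(U_w^{-1}XU_w)=U_w^{-1}(\nabla X)U_w\qquad(X=B,\,B').
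\end{equation}

For a polynomial $\psi$, consider the Poincar\'e series
\[
\Theta_w\psi:=\sum_{\lambda\in\Lambda}T_\lambda U_w^{-1}\psi\in V.
\]
It converges locally uniformly, together with all its derivatives in $w$. We call $\xi\in\C^n$ {\it reduced} if $|\xi|\leq|\xi+\lambda|$ for all $\lambda\in\Lambda$. Every $\xi$ with $|\xi|\leq8\sqrt K$ is reduced.

\begin{lemma}\label{L4.1}
Let $\psi$ be a polynomial with coefficients in a normed space such that $\|\psi(\xi)\|\leq e^{|\xi|^2/4}$ for $|\xi|\geq8\sqrt K$. Then for every reduced $\xi$,
\[
e^{-|\xi|^2/2}\,\|(U_w\Theta_w\psi)(\xi)-\psi(\xi)\|\leq e^{-K}.
\]
\end{lemma}

\begin{proof}
The left side is at most $\sum_{\lambda\neq0}\|\psi(\xi+\lambda)\|e^{-|\xi+\lambda|^2/2}$. Since $\xi$ is reduced, $|\xi+\lambda|\geq|\lambda|/2\geq8\sqrt K$ for $\lambda\neq0$. So this sum is at most $\sum_{\lambda\neq0}e^{-|\lambda|^2/16}$. The open balls of radius $\sqrt\mu/2$ around the lattice points are disjoint. Hence for $k\geq1$, at most $(2k+3)^{2n}\leq25^{nk}$ lattice points satisfy $k\sqrt\mu\leq|\lambda|<(k+1)\sqrt\mu$. As $n\leq K$, the sum is at most $\sum_{k\geq1}25^{nk}e^{-16Kk}\leq e^{-K}$.
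\end{proof}

We first apply the lemma to $s_w:=\Theta_w1$ and $s_{w,a}:=\Theta_w\xi_a$. For $x\in A$ and $(z,w)\in W$, it gives
\begin{equation}\label{4.3}
|s_w|(x)\leq2,\qquad|s_{w,a}|(x)\leq2,\qquad|s_w|(z)\geq\tfrac12e^{-R^2/2}.
\end{equation}
In particular $L$ is base point free. The kernel $M$ of the evaluation map $\mathrm{ev}:V\otimes\sO_A\to L$ is thus a holomorphic subbundle, with fibers $M_w=\{f\in V\mid f(w)=0\}$. We give $M_w$ the norm
\begin{equation}\label{4.4}
\|f\|_w:=\sup_{x\in A}\frac{|f|(x)}{\varrho(x,w)},\qquad\varrho(x,w):=\min\{1+d(x,w),\,8\sqrt K\}.
\end{equation}
Then $U_w:M_w\to\sF$ has norm at most one. The purpose of $\varrho$ is to absorb the factor $\xi-\delta$ in \eqref{3.3}, which can be as large as $R$ even when $\xi=0$.

Let $g$ be a $\Hom(M_w,V)$-valued form on $W$, and let $x\in A$. Write $x=w+\xi$ with $\xi$ reduced, so that $r=|\xi|=d(x,w)$. We denote by $g[x]$ the $M_w^*$-valued form
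\[
f\longmapsto e^{-r^2/2}\,(U_w\,gf)(\xi).
\]
This is the value of $gf$ at $x$, expressed in a unit frame of $L_x$.

\begin{proposition}\label{P4.2}
Assume \eqref{4.1}. There is a weight $g^M$ for $M$ such that, for all $(z,w)\in W$ and $x=w+\xi$ as above,
\begin{equation}\label{4.5}
g^M[x]=G_x+E_x,\qquad\|E_x\|\leq C\,\varrho(x,z),
\end{equation}
where $G_x:=e^{-r^2/2}\,G(\xi)\circ U_w$ if $r\leq2R$, and $G_x:=0$ if $r>2R$.
\end{proposition}

\begin{proof}
Define forms with values in $\Hom(M_w,V)$, $\Hom(M_w,L_z)$ and $\Hom(L_z,V)$ respectively by
\[
\beta:=\Theta_wB'U_w,\qquad b:=\mathrm{ev}_z\,U_w^{-1}BU_w,\qquad\varsigma:=\frac{s_w}{s_w(z)}.
\]
Here $\mathrm{ev}_z$ is evaluation at $z$. Replacing the lift $(z,w)$ by $(z+\lambda,w+\lambda)$ conjugates $U_w^{-1}XU_w$ by $T_\lambda$ and multiplies $s_w$ by a scalar. So the three forms are well defined on $W$. Their coefficients are holomorphic in $z$. Put
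\begin{equation}\label{4.6}
\gamma:=b-\mathrm{ev}_z\,\beta,\qquad g^M:=I-\nabla(\beta+\varsigma\gamma),
\end{equation}
where $I$ is now the inclusion $M_w\to V$.

We check that $g^M$ is a weight. It is $\nabla$-closed because $I$ is holomorphic. The components of $\beta+\varsigma\gamma$ have bidegrees $(k+1,k)$, so those of $g^M$ have bidegrees $(k,k)$, and they contain no $d\bar z$. On the diagonal $\iota$ vanishes, so $g^M_0=I$ there. Finally, $\mathrm{ev}_z\,\varsigma=1$, and $\mathrm{ev}_z$ commutes with $\nabla$. So \eqref{4.2} and Lemma \ref{L3.1} give
\[
\mathrm{ev}_z\,g^M=\mathrm{ev}_z-\nabla b=\mathrm{ev}_z\,U_w^{-1}GU_w=0,
\]
the last equality because $(G\varphi)(\delta)=0$. Thus $g^M$ takes values in $\Hom(M_w,M_z)$.

Next we bound the correction term $\nabla(\varsigma\gamma)=\varsigma\,\nabla\gamma-\db\varsigma\wedge\gamma$. By \eqref{4.2} we have $\nabla\beta=\Theta_w(\nabla B')U_w$. By Proposition \ref{P3.2}(b), Lemma \ref{L4.1} applies to the polynomials $B'(\xi)$ and $(\nabla B')(\xi)$. At the reduced point $\delta$ it shows that, in a unit frame of $L_z$ and up to errors of norm at most $e^{-K}$, the forms $\gamma$ and $\nabla\gamma$ are equal to
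\[
e^{-|\delta|^2/2}B''(\delta)\circ U_w\qquad\text{and}\qquad e^{-|\delta|^2/2}(\nabla B'')(\delta)\circ U_w.
\]
By Proposition \ref{P3.2}(a), $\|\gamma\|$ and $\|\nabla\gamma\|$ are at most $2e^{-K/2}$. Moreover,
\[
\frac{\partial\varsigma}{\partial\bar w_a}=\frac{s_{w,a}}{s_w(z)}-\frac{s_{w,a}(z)\,s_w}{s_w(z)^2}.
\]
Hence \eqref{4.3} and $K\geq4R^2$ give
\[
\|\nabla(\varsigma\gamma)[x]\|\leq Cn\,e^{R^2}e^{-K/2}\leq C.
\]
Applying Lemma \ref{L4.1} once more, now at $\xi$, we conclude that
\begin{equation}\label{4.7}
\big\|\,g^M[x]-e^{-r^2/2}(I-\nabla B')(\xi)\circ U_w\,\big\|\leq C.
\end{equation}

If $r\leq2R$, then \eqref{4.5} follows from \eqref{4.7} and Proposition \ref{P3.2}(a), since $I-\nabla B'=G+\nabla B''$ on $\sF$ and $\varrho\geq1$. If $r>2R$, then $d(x,z)\geq r/2$, and so $\varrho(x,z)\geq\frac12\min\{r,8\sqrt K\}$. For $r\leq8\sqrt K$, we now obtain \eqref{4.5} from Proposition \ref{P3.2}(c). For $r>8\sqrt K$, the term $\nabla B'$ in \eqref{4.7} contributes at most $1$ by Proposition \ref{P3.2}(b), and the term $I$ contributes at most $8\sqrt K$ by \eqref{4.4}. So \eqref{4.5} holds in this case too.
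\end{proof}

\section{Higher syzygies}\label{S5}

We now multiply the weights together and prove the theorems of Section \ref{S1}. Fix integers $j,q\geq1$, and assume \eqref{4.1} for the moment. The bundle $\sE:=M^{\otimes j}\otimes L^{\otimes q}$ has the weight
\[
g:=(g^M)^{\otimes j}\otimes(g^L)^{\otimes q}.
\]
An element $F\in M_w^{\otimes j}$ is a section of $L\boxtimes\dots\boxtimes L$ on $A^j$. We extend \eqref{4.4} by setting
\begin{equation}\label{5.1}
\|F\|_w:=\sup_{x_1,\dots,x_j\in A}\frac{|F|(x_1,\dots,x_j)}{\varrho(x_1,w)\cdots\varrho(x_j,w)}.
\end{equation}
With the metric of $L$, this gives a norm on $\sE_w$. If $\ell$ and $\ell'$ are linear functionals on $M_w^{\otimes k}$ and $M_w^{\otimes k'}$, then
\begin{equation}\label{5.2}
\|\ell\otimes\ell'\|\leq\|\ell\|\,\|\ell'\|,
\end{equation}
as one sees by first applying $\ell$ with the last $k'$ variables fixed.

For $\mathbf x=(x_1,\dots,x_j)\in A^j$, let $g[\mathbf x]$ be the $\sE_w^*$-valued form obtained by composing $g$ with evaluation at $\mathbf x$. In unit frames, and up to a scalar of modulus one,
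\begin{equation}\label{5.3}
g[\mathbf x]=e^{-q|\delta|^2/2}\,e^{q\Omega}\wedge g^M[x_1]\otimes\dots\otimes g^M[x_j].
\end{equation}
In the next lemma $dV$ is Lebesgue measure. It is important that the integral in $w$ is taken with $\mathbf x$ fixed.

\begin{lemma}\label{L5.1}
For all $z\in A$ and $\mathbf x\in A^j$,
\[
\int_{R/2\leq|\delta|<R}\|g[\mathbf x]\|\,dV(w)\leq C^{n+j}\,e^{-R^2/16}\prod_{i=1}^j\varrho(x_i,z).
\]
\end{lemma}

\begin{proof}
Fix a lift of $z$, and let $y_i$ be a lift of $x_i$ nearest to it. Put $\varrho_i=\varrho(x_i,z)$, $b_i=1+|y_i-w|^2$, and
\[
h(w):=1+\sum_{i=1}^j\sum_{a=1}^n a!\,b_i^{-a}.
\]

{\it Step 1.} Fix $w$ with $|\delta|<R$. Let $S$ be a set of indices $i$ with $d(x_i,w)\leq2R$. We claim that
\begin{equation}\label{5.4}
\Big\|e^{\Omega}\wedge\bigotimes_{i\in S}G_{x_i}\Big\|\leq C^{n+j}\,h(w)\prod_{i\in S}\varrho_i.
\end{equation}
For $i\in S$, the lift of $x_i$ nearest to $w$ lies within $3R$ of $z$, so it is $y_i$. Hence $v_i:=y_i-z$ plays the role of $\xi-\delta$ in \eqref{3.3}, and $|v_i|\leq\varrho_i$. By \eqref{3.3} and \eqref{3.4},
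\[
G_{x_i}=\int_0^1e^{\tau_i\Omega}\wedge\Big[\ell_{i,0}+\tau_i\,(v_i\cdot d\bar w)\wedge\sum_{a=1}^n\ell_{i,a}\,dw_a\Big]d\tau_i,
\]
where the functionals $\ell_{i,a}\in M_w^*$ depend on $\tau_i$ and satisfy
\[
\|\ell_{i,0}\|\leq C\varrho_i\,b_ie^{-\tau_ib_i/2},\qquad\|\ell_{i,a}\|\leq C\,b_ie^{-\tau_ib_i/2}\quad(a\geq1).
\]

Multiply these expressions together and with $e^\Omega$. The exponentials combine to $e^{\sigma\Omega}$, where $\sigma:=1+\sum_{i\in S}\tau_i$. The integrand becomes a sum over the subsets $T\subset S$ of indices for which the second term in the bracket is chosen. Only subsets with $k:=|T|\leq n$ contribute.

For such a $T$, each coefficient of $\bigwedge_{i\in T}v_i\cdot d\bar w$ has modulus at most $\prod_{i\in T}\varrho_i$, by Hadamard's inequality. Each coefficient of the product of the forms $\sum_a\ell_{i,a}dw_a$, $i\in T$, is a signed sum of $k!$ tensor products of the $\ell_{i,a}$. The product of these two forms has at most $4^n$ coefficients. Only the components of $e^{\sigma\Omega}$ of bidegree at most $(n-k,n-k)$ matter, and their total norm is at most $2^n\sigma^{n-k}$. By \eqref{5.2}, the term indexed by $T$ thus has norm at most
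\[
8^n\,\sigma^{n-k}\,k!\prod_{i\in T}\tau_i\cdot\prod_{i\in S}C\varrho_i\,b_ie^{-\tau_ib_i/2}.
\]
The inequality of arithmetic and geometric means gives $k!\prod_{i\in T}\tau_i\leq\sigma^k$. There are at most $2^j$ subsets $T$, so the left side of \eqref{5.4} is at most $C^{n+j}J\prod_{i\in S}\varrho_i$, where
\[
J:=\int_{[0,\infty)^S}\sigma^n\prod_{i\in S}b_ie^{-\tau_ib_i/2}\,d\tau_i=\sum_{(a_i)}\frac{n!}{(n-a)!}\,2^{|S|+a}\prod_{i\in S}b_i^{-a_i}.
\]
Here we have expanded $\sigma^n$ by the multinomial theorem, and the sum runs over the tuples $(a_i)_{i\in S}$ of nonnegative integers with $a:=\sum a_i\leq n$. There are at most $2^{n+j}$ such tuples. For each of them $n!/(n-a)!\leq2^na!$, and $a!\prod b_i^{-a_i}\leq h(w)$, as one sees by replacing every $b_i$ by the smallest one. This proves \eqref{5.4}.

{\it Step 2.} For $|\delta|\geq R/2$ we have $|\delta|^2/2\geq n$. Hence
\[
e^{-(q-1)|\delta|^2/2}\,\|e^{(q-1)\Omega}\|\leq e^{-(q-1)n}q^n\leq1,\qquad e^{-|\delta|^2/2}\leq e^{-R^2/16}e^{-|\delta|^2/4}.
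\]
Insert $g^M[x_i]=G_{x_i}+E_{x_i}$ into \eqref{5.3} and expand into $2^j$ terms. From \eqref{4.5}, \eqref{5.2} and \eqref{5.4} we get
\begin{equation}\label{5.5}
\|g[\mathbf x]\|\leq C^{n+j}\,e^{-R^2/16}\,h(w)\,e^{-|z-w|^2/4}\prod_{i=1}^j\varrho_i.
\end{equation}

{\it Step 3.} It remains to integrate. For $1\leq a\leq n$, use $a!\,b_i^{-a}=a\int_0^\infty\tau^{a-1}e^{-\tau b_i}d\tau$. Completing the square in $w$ gives
\[
\int_{\C^n}a!\,b_i^{-a}\,e^{-|z-w|^2/4}\,dV(w)\leq a\int_0^\infty\tau^{a-1}e^{-\tau}\Big(\frac{\pi}{\tau+\frac14}\Big)^nd\tau\leq a\,(4\pi)^n,
\]
because $\tau^{a-1}(\tau+\frac14)^{-n}\leq(\tau+\frac14)^{a-1-n}\leq4^n$. Therefore
\[
\int_{\C^n}h(w)\,e^{-|z-w|^2/4}\,dV(w)\leq(1+jn^2)(4\pi)^n\leq C^{n+j},
\]
and the lemma follows from \eqref{5.5}.
\end{proof}

\begin{proposition}\label{P5.2}
There is an absolute constant $C_3$ with the following property. If $j\geq1$ and $m(A,L)\geq C_3(n+j)$, then $L$ is base point free and
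\[
H^\nu(A,M^{\otimes j}\otimes L^{\otimes q})=0\qquad\text{for all }\nu\geq1\text{ and }q\geq1.
\]
\end{proposition}

\begin{proof}
Suppose first that $R$ and $K$ satisfy \eqref{4.1}. Then $L$ is base point free by \eqref{4.3}. For a smooth $\sE$-valued $(0,\nu)$-form $\alpha$, let $\|\alpha\|_\infty:=\sup_w\|\alpha(w)\|$, where the coefficients are measured by \eqref{5.1}. This norm is equivalent to the supremum norm of any Hermitian metric on $\sE$.

Let $\alpha$ be $\db$-closed. Evaluate a coefficient of $(\sS\alpha)(z)$ at $\mathbf x\in A^j$. By \eqref{2.3}, the result has modulus at most
\[
2^n\cdot Cn\cdot\|\alpha\|_\infty\int_{R/2\leq|\delta|<R}\|g[\mathbf x]\|\,dV(w).
\]
Apply Lemma \ref{L5.1}, divide by $\prod_i\varrho(x_i,z)$, and take the supremum over $\mathbf x$. Since $\sS\alpha$ has at most $2^n$ coefficients, we obtain
\begin{equation}\label{5.6}
\|\sS\alpha\|_\infty\leq C_4^{\,n+j}\,e^{-R^2/16}\,\|\alpha\|_\infty
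\end{equation}
with an absolute constant $C_4\geq1$. In particular, $C_4$ does not depend on $R$ or $K$.

Now choose
\[
R^2=16\,(n+j)\log(2C_4),\qquad K=\lceil C_2R^2\rceil.
\]
The first two conditions in \eqref{4.1} hold. The third follows from $m(A,L)\geq C_3(n+j)$ if the absolute constant $C_3$ is large enough. With this choice, \eqref{5.6} gives $\|\sS\alpha\|_\infty\leq\frac12\|\alpha\|_\infty$. By Proposition \ref{P2.2}, the forms $\sS^k\alpha$ all represent the class of $\alpha$, and they tend to zero uniformly as $k\to\infty$. This class therefore pairs to zero with every $\db$-closed $\sE^*$-valued $(n,n-\nu)$-form, and it vanishes by Serre duality.
\end{proof}

\medskip\noindent
{\it Proof of Theorem \ref{T1.3}.} We use the standard criterion (see \cite[\S1]{EL}): an ample and base point free line bundle $L$ has property $(N_p)$ if
\begin{equation}\label{5.7}
H^1\big(A,\textstyle\bigwedge^jM\otimes L^{\otimes q}\big)=0\qquad\text{for }1\leq j\leq p+1\text{ and }q\geq1.
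\end{equation}
Take $C_0=2C_3$. For $j\leq p+1$ we have $n+j\leq2(n+p)$, so Proposition \ref{P5.2} applies. Since $\bigwedge^jM$ is a direct summand of $M^{\otimes j}$, it gives \eqref{5.7}. \qed

\begin{remark}\label{R5.3}
For all $n\geq1$ and $p\geq0$, there is an $(A,L)$ of dimension $n$ with $m(A,L)>(n+p)/10$ that does not have property $(N_p)$. It is one of the following two examples.

(i) By \eqref{1.2}, there is a principal polarization with $m(A,L)>n/(\pi e)$. It has only one section, so it fails $(N_0)$.

(ii) Let $N$ be a line bundle of degree $p+2$ on $E=\C/\mathbb Z[\sqrt{-1}]$, and take $A=E^n$ and $L=N\boxtimes\dots\boxtimes N$. Then $m(A,L)=p+2$. It is classical that $N$ fails $(N_p)$. The section ring of $N$ is a graded retract of that of $L$: multiply by the powers of a fixed section on $E^{n-1}$, and restrict to a fiber on which that section does not vanish. So the Koszul cohomology of $N$ is a direct summand of that of $L$, and $L$ fails $(N_p)$ too.

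It remains to note that $\max\{n/(\pi e),\,p\}\geq(n+p)/(1+\pi e)>(n+p)/10$.
\end{remark}

\medskip\noindent
{\it Proof of Theorem \ref{T1.4}.} Fix a type $(d_1,\dots,d_n)$ with $d_1\cdots d_n\geq C_1^n(1+p/n)^n$. By \eqref{1.2}, some $(A,L)$ of this type satisfies
\[
m(A,L)>\frac n{\pi e}\cdot C_1\Big(1+\frac pn\Big)=C_0(n+p).
\]
It has property $(N_p)$ by Theorem \ref{T1.3}. Property $(N_p)$ is Zariski open in families of polarized abelian varieties, by semicontinuity of Koszul cohomology, and the moduli space of the given type is irreducible. Hence a general member has property $(N_p)$. For the last assertion, apply this to the type $(kd_1,\dots,kd_n)$, for which $h^0\geq k^n$. \qed

\end{document}
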